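\documentclass[a4paper,11pt]{amsart}
\usepackage[text={440pt,660pt},centering]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Er}{\mathbb E_\rho}
\newcommand{\Pro}{\mathbb P_\rho}
\newcommand{\EE}{\mathbf E}
\renewcommand{\a}{\mathbf a}
\newcommand{\ab}{\bar{\mathbf a}}
\newcommand{\as}{\bar{\mathbf a}_{\mathrm s}}
\newcommand{\cc}{\mathbf c}
\newcommand{\DD}{\mathbf D}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hb}{\mathcal H_{\mathrm b}}
\newcommand{\NN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\1}{\mathbf 1}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
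\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title[Long-time tail of a tagged particle]{Long-time tail of a tagged particle in an infinite interacting particle system on continuum configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We follow one particle in an infinite system of diffusions on $\R^d$, in Poisson equilibrium, where the diffusivity of each particle depends on its neighbours. We prove that its velocity autocorrelation is $-\kappa t^{-1-d/2}$, up to an error of smaller polynomial order, in every dimension and at every density. The amplitude $\kappa$ is the one given by mode-coupling theory, and is explicit in terms of the bulk and self-diffusion matrices. We also prove a Gaussian upper bound and a quenched local limit theorem, with a rate, for the transition density of the particle. The coefficients are only assumed to be measurable, local and uniformly elliptic.

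\bigskip
\noindent\textsc{MSC 2020:} 82C22, 60K35, 35B27.

\medskip
\noindent\textsc{Keywords:} interacting particle system, tagged particle, long-time tail, heat kernel estimate, chaos expansion.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the motion of a single particle in the infinite system studied by Gu \cite{Gu}. We begin with the model. Let $d\ge1$, and let $\Pro$ be the law of the Poisson point process $\mu$ of density $\rho>0$ on $\R^d$, with expectation $\Er$. Let $\a_\circ(\mu)$ be a symmetric matrix which is a measurable function of the restriction of $\mu$ to the unit ball $B_1$, with $\mathrm{Id}\le\a_\circ\le\Lambda\,\mathrm{Id}$. Set $\a(\mu,x):=\a_\circ(\mu(x+\cdot))$. Each particle diffuses with the operator $\nabla\cdot\a\nabla$. We add a \emph{tagged particle} that obeys the same rule. Its position $X_t$ and the configuration $\mu_t$ of the other particles form the Markov process with Dirichlet form
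\begin{equation}\label{eq:form}
\int_{\R^d}\Er\Big[\nabla_xF\cdot\a(\mu+\delta_x,x)\nabla_xF+\int\nabla_yF\cdot\a(\mu+\delta_x,y)\nabla_yF\,\d\mu(y)\Big]\d x .
\end{equation}
Here $F=F(x,\mu)$, and $\nabla_y$ is the gradient in the position of the particle $y$ of $\mu$. We start from $X_0=0$. We write $\EE_\mu$ for the expectation given $\mu_0=\mu$, and $\EE:=\Er\EE_\mu$.

The \emph{velocity autocorrelation} in the direction $p\in\R^d$ is
\[
Z_p(t):=\frac12\frac{\d^2}{\d t^2}\EE[(p\cdot X_t)^2],\qquad t>0 .
\]
It vanishes for independent particles, and measures the memory created by the interaction. Let $\ab=\ab(\rho)$ be the \emph{bulk diffusion matrix} and $\as=\as(\rho)$ the \emph{self-diffusion matrix}. Their variational definitions are recalled in \eqref{eq:ab}.

\begin{theorem}[Long-time tail]\label{thm:tail}
The map $\rho\mapsto\as(\rho)$ is $C^1$ on $(0,\infty)$. Set
\begin{equation}\label{eq:kappa}
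\cc:=\ab-\partial_\rho(\rho\,\as),\qquad \DD:=\ab+\as,\qquad
\kappa_p:=\frac{\cc p\cdot\DD^{-1}\cc p}{2\rho\,(4\pi)^{d/2}\sqrt{\det\DD}} .
\end{equation}
There exist $\beta(d,\Lambda)>0$ and $C(d,\Lambda,\rho)<\infty$ such that, for $|p|=1$ and $t\ge1$,
\begin{equation}\label{eq:main}
\big|Z_p(t)+\kappa_p\,t^{-1-\frac d2}\big|\le C\,t^{-1-\frac d2-\beta}.
\end{equation}
\end{theorem}

The amplitude is non-zero in natural examples; see Section~\ref{sec:example} and Remark~\ref{rem:small}. Integrating \eqref{eq:main} with the help of \eqref{eq:msd} gives the correction to the diffusive law. For a constant $c_p\ge0$ and a possibly smaller $\beta>0$,
\[
\tfrac12\EE[(p\cdot X_t)^2]-t\,p\cdot\as p=
\begin{cases}
4\kappa_p\,t^{1/2}+O(t^{1/2-\beta}),& d=1,\\
\kappa_p\log t+O(1),& d=2,\\
c_p-\frac{4\kappa_p}{d(d-2)}\,t^{1-d/2}+O(t^{1-d/2-\beta}),& d\ge3 .
\end{cases}
\]

The second result is a Nash--Aronson type bound and a local limit theorem for the particle. Let $\bar\Psi_t$ be the heat kernel of $\nabla\cdot\as\nabla$.

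\begin{theorem}[Heat kernel]\label{thm:hk}
For $t>0$ and $\Pro$-almost every $\mu$, the law of $X_t$ given $\mu_0=\mu$ has a smooth density $\Psi^\mu_t$. For every $q\in[1,\infty)$ there is $C(d,\Lambda,\rho,q)<\infty$ such that, for all $t>0$ and $x\in\R^d$,
\begin{equation}\label{eq:gauss}
\Er[\Psi_t^\mu(x)^q]^{1/q}\le C\,t^{-d/2}\exp\Big(-\frac{|x|^2}{Ct}\Big).
\end{equation}
Moreover, there exist $\beta(d,\Lambda)>0$ and $C(d,\Lambda,\rho)<\infty$ such that, for $t_0\ge1$,
\begin{equation}\label{eq:llt}
\Er\Big[\sup_{t\ge t_0}\sup_{x\in\R^d}t^{d}\,|\Psi_t^\mu(x)-\bar\Psi_t(x)|^2\Big]\le C\,t_0^{-\beta}.
\end{equation}
In particular, the local limit theorem holds for almost every initial configuration.
\end{theorem}

Long-time tails were discovered numerically by Alder and Wainwright \cite{AW}. When momentum is not conserved, the expected tail is negative and of order $t^{-1-d/2}$. This was predicted for the Lorentz gas in \cite{EW}, for Brownian hard spheres in \cite{HHK}, and for lattice gases in \cite{BK}; see \cite{EMDB} for the mode-coupling argument. For our model that argument runs as follows. In a slowly varying density profile, the diffusion equation for a colour (compare \cite{Qu}) gives the tagged particle the drift $-\rho^{-1}\cc\nabla\rho$. Density fluctuations are a white noise of variance $\rho$, and they diffuse with matrix $\DD$ relative to the particle. Minus the autocorrelation of the drift is then $-\kappa_pt^{-1-d/2}$.

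On the mathematical side, the central limit theorem for tagged particles goes back to \cite{KV,DFGW}; see \cite{Os} for interacting Brownian particles. For the symmetric exclusion process, Landim, Olla and Varadhan proved the smoothness of the self-diffusion matrix \cite{LOV1} and the convergence, without a rate, of its finite-volume approximations \cite{LOV2}. Giunti, Yu Gu and Mourrat \cite{GYM} obtained a diffusive upper bound on the transition probability. In a \emph{static} random medium the decay of the environment was studied in \cite{Mo}, and the upper bound $t^{-1-d/2}$ follows from \cite{GNO}.

The quantitative results on the present model concern untagged observables. They include the variance bound $t^{-d/2}$, up to logarithms, of \cite{Gu}, the homogenization of $\ab$ \cite{GGM}, its smoothness \cite{GGMN}, and the equilibrium fluctuations \cite{GMN}. The sharp variance asymptotics of \cite{JLQY} was extended to non-gradient exclusion by Gu and Yang \cite{GY}. The quantitative analysis of a tagged particle is raised as a problem in \cite{GGM}. We know of no earlier proof of the tail \eqref{eq:main}, with its amplitude, for a tagged particle among interacting particles at a fixed positive density.

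The proof has three ingredients.

Firstly, we work throughout with the kernels of the Poisson chaos expansion. They are functions of finite sets of points, and the coefficient $\a$ changes such a set only near one of its points. Hence the diameter of the set can be used as a weight. This gives a short proof of a localization estimate in the spirit of \cite{Gu,JLQY}, by Davies' method \cite{Da}. We also bound the number of points uniformly in time, through a triangular structure of the kind used in \cite{LOV1,GGMN}.

Secondly, we homogenize the semigroup on all chaoses at once, with an algebraic rate. Two-scale expansions for untagged systems appear in \cite{GMN,GY}. Ours replaces one point of a set by a small cluster carrying a corrector. The decay of the correctors comes from a perturbation of the Helmholtz projection, as in \cite{CS}.

Finally, an iteration over time scales, in the manner of \cite{BKL}, turns this small rate into exact asymptotics. Only a dipole moment survives, and an exact identity shows that it equals $\rho^{-1}\cc p$.

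We do not obtain the optimal $\beta$ or an off-diagonal lower bound matching \eqref{eq:gauss}. The method uses the Poisson structure, so it does not cover interaction through a potential.

Section~\ref{sec:pre} sets up the kernels and the model. Section~\ref{sec:strategy} deduces the two theorems from three estimates. The first of these is proved in Section~\ref{sec:loc}, and the other two in Section~\ref{sec:tools}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
Constants $C,c$ depend on $d,\Lambda,\rho$, and are locally uniform in $\rho\in(0,\infty)$. The exponents $\alpha,\beta>0$ depend only on $d,\Lambda$, and $\beta$ may decrease from one statement to the next. We fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\subsubsection{Kernels}
Let $D_yF(\mu):=F(\mu+\delta_y)-F(\mu)$, and $D_S:=\prod_{y\in S}D_y$ for a finite set $S\subset\R^d$. Equip the finite sets with the measure $\d S:=\sum_{m\ge0}\frac{\rho^m}{m!}\d y_1\cdots\d y_m$. The \emph{kernel} of $F$ is the function $S\mapsto\Er[D_SF]$. Passing to the kernel is a unitary map from $L^2(\Pro)$ onto $L^2(\d S)$ \cite[Chapter~18]{LP}. We use the same letter for $F$ and its kernel, and the following elementary facts.
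\begin{itemize}
\item[(K1)] The kernel of $D_yF$ is $S\mapsto F(S\cup\{y\})$.
\item[(K2)] $F$ depends only on the particles in $U$ if and only if its kernel is supported on subsets of $U$. If $F,F'$ depend on disjoint regions $U,U'$, the kernel of $FF'$ is $F(S\cap U)F'(S\cap U')$ for $S\subset U\cup U'$.
\item[(K3)] $\int\sum_{T\subset S}h(T,S\setminus T)\,\d S=\iint h(T,S)\,\d T\,\d S$ for $h\ge0$.
\end{itemize}

A \emph{tagged set} is a finite set with a distinguished point $x_0$. The kernel of $F(x_0,\mu)$ is a function on tagged sets, with measure $\d x_0\,\d S$. From now on all sets are non-empty, and $x_0$ counts as one of their points. Let
\[
\NN(S):=|S|,\qquad r(S):=\operatorname{diam}S,\qquad \delta(S):=\min\{|x-y|:x,y\in S,\ x\ne y\},
\]
with $\delta=\infty$ on singletons. We also view these as multiplication operators. The sets with $m+1$ points form the \emph{level} $m$. On each level, $r$ and $\delta$ are $\sqrt2$-Lipschitz for the Euclidean norm.

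\subsubsection{Fields}
A \emph{field} is a function $G(S,z)\in\mathbb C^d$ of a set $S$ and an \emph{active point} $z\in S$, with $|G(S)|^2:=\sum_{z\in S}|G(S,z)|^2$. The points other than $z$ and $x_0$ are called \emph{spectators}. As a function of the spectators, $G$ is the kernel of a random vector $G_z(\mu)$. The operator $\a$ multiplies this vector by $\a(\mu+\delta_{x_0}+\delta_z,z)$. Here $\delta_z$ is omitted if $z=x_0$, and $\delta_{x_0}$ is omitted for untagged sets. By (K2),
\begin{itemize}
\item[(A)] $\a$ is self-adjoint, $1\le\a\le\Lambda$, and $\a$ acts only on the spectators in $B_1(z)$. All other points are parameters.
\end{itemize}
The gradient of a kernel is the field $\nabla u(S,z):=\nabla_zu(S)$, and $\nabla^*$ is its adjoint. For a field $G$, $\nabla G$ denotes all first derivatives on each level.

\subsubsection{Shapes}
A \emph{shape} is a set modulo translations. On level $m$ we use as coordinates the positions $y_1,\dots,y_m$ relative to $x_0$, or to any one point if the set is untagged. The measure on shapes is $\frac{\rho^m}{m!}\d y$ in the tagged case and $\frac{\rho^m}{(m+1)!}\d y$ in the untagged case. Thus the measure on sets is the product of the measure on shapes with $\d c$, respectively $\rho\,\d c$, where $c$ is the barycentre.

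For $k\in\R^d$, let $\HH_k$ be the space of kernels on tagged sets such that $u(S+h)=e^{ik\cdot h}u(S)$ and $|u|^2$ is integrable over shapes. Taking $x_0=0$ identifies $\HH_k$ with $L^2(\Pro)$. Let $\Hb$ be the $L^2$ space of untagged shapes. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and scalar product of kernels and fields in all these spaces.

\subsection{Construction of model}

By the Mecke formula and (K1), the form \eqref{eq:form} is the integral of $\nabla u\cdot\a\nabla u$ over tagged sets, where $u$ is the kernel of $F$. Its domain is the closure of the smooth local functions, which is the space of kernels with $u,\nabla u\in L^2$. The form is comparable to that of independent Brownian particles, and it defines a diffusion as in \cite{Os,GMN}.

On each of $\HH_k$ and $\Hb$, we set $H:=\nabla^*\a\nabla$, in the sense of forms, and $P_t:=e^{-tH}$. Let $\1_k\in\HH_k$ equal $e^{ik\cdot x_0}$ on level $0$ and vanish elsewhere. The Fourier transform in the global translation gives
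\begin{equation}\label{eq:char}
\EE_\mu[e^{ik\cdot X_t}]=(P_t\1_k)(\mu).
\end{equation}

For $p\in\R^d$, we also write $p$ for the field equal to $p$ on level $0$ and to zero elsewhere. In $\HH_0$ it is the vector $p$ attached to the tagged particle. In $\Hb$ it is the vector $p$ attached to every particle. The two diffusion matrices are defined by
\begin{equation}\label{eq:ab}
p\cdot\as p:=\inf_{\psi\in\HH_0}\la p+\nabla\psi,\a(p+\nabla\psi)\ra,\qquad
p\cdot\ab p:=\inf_{\psi\in\Hb}\la p+\nabla\psi,\a(p+\nabla\psi)\ra .
\end{equation}
These are the usual infinite-volume formulas, written for kernels; compare \cite[Appendix~B]{GGM}. In both spaces gradients vanish on level $0$, so both matrices lie between $\mathrm{Id}$ and $\Lambda\,\mathrm{Id}$.

For $\lambda>0$, in either $\HH_0$ or $\Hb$, let $\phi^\lambda$ solve
\begin{equation}\label{eq:massive}
\lambda\phi^\lambda+\nabla^*G^\lambda=0,\qquad G^\lambda:=\a(p+\nabla\phi^\lambda).
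\end{equation}
The value of $G^\lambda$ on level $0$ is denoted by $\as^\lambda p$, respectively $\ab^\lambda p$. These symmetric matrices are given by \eqref{eq:ab} with $\lambda\|\psi\|^2$ added to the functional. They decrease to $\as$ and $\ab$ as $\lambda\downarrow0$.

In $\HH_0$, set $b:=\nabla^*\a p$, an element of the dual of the form domain. Then $\phi^\lambda=-(\lambda+H)^{-1}b$. The next lemma is classical (see \cite{DFGW,Da}), and we include the proof.

\begin{lemma}\label{lem:msd}
For $h\in\R^d$ and $t>0$, we have $\EE[e^{h\cdot X_t}]\le e^{\Lambda|h|^2t}$ and
\begin{equation}\label{eq:msd}
Z_p(t)=-\la b,P_tb\ra,\qquad \tfrac12\EE[(p\cdot X_t)^2]=t\,p\cdot\as p-\int_0^\infty\min(s,t)\,Z_p(s)\,\d s .
\end{equation}
\end{lemma}

\begin{proof}
Identify $\HH_k$ with $\HH_0$ through the factor $e^{ik\cdot x_0}$. This adds $iku$ to the tagged component of $\nabla u$. The resulting operators $H(k)$ have a common form domain and depend holomorphically on $k\in\mathbb C^d$. Since $\Re H(-ih)\ge-\Lambda|h|^2$, the first claim follows from \eqref{eq:char}.

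Let $\1=\1_0$. By \eqref{eq:massive},
\[
(\lambda+H(\eps p))(\1+i\eps\phi^\lambda)=\lambda\1+\eps^2f_\eps,
\]
where $f_\eps$ is bounded in the dual of the form domain and $\la\1,f_\eps\ra=p\cdot\as^\lambda p+O(\eps)$. Pair this with $(\lambda+H(\eps p))^{-1}\1$, which equals $\lambda^{-1}\1+O(\eps)$ in the form norm. Using $\la\1,\phi^\lambda\ra=0$, we get
\[
\la\1,(\lambda+H(\eps p))^{-1}\1\ra=\lambda^{-1}-\eps^2\lambda^{-2}p\cdot\as^\lambda p+O(\eps^3).
\]
Hence the Laplace transform of $\frac12\EE[(p\cdot X_t)^2]$ is
\[
\lambda^{-2}p\cdot\as^\lambda p=\lambda^{-2}\big(\la p,\a p\ra-\la b,(\lambda+H)^{-1}b\ra\big).
\]
Inverting it gives \eqref{eq:msd}, because $\int_0^\infty\la b,P_sb\ra\,\d s=\la p,\a p\ra-p\cdot\as p$.
\end{proof}

\subsection{A case with non-zero amplitude}\label{sec:example}
Take $\a_\circ=(1+\1_{\{\mu(B_1)=1\}})\mathrm{Id}$, the example of \cite{Gu}. By isotropy $\ab$, $\as$ and $\cc$ are scalars. Choosing $\psi=0$ in \eqref{eq:ab} gives $1\le\ab,\as\le1+e^{-\rho|B_1|}$. The Cauchy--Schwarz inequality gives $\ab\ge\Er[\a_\circ(\mu+\delta_0)^{-1}]^{-1}>1$. Therefore
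\[
\int_0^\infty\cc\,\d\rho=\lim_{\rho\to\infty}\Big(\int_0^\rho\ab-\rho\,\as(\rho)\Big)=\int_0^\infty(\ab-1)\,\d\rho>0 .
\]
As $\cc$ is continuous (Proposition~\ref{prop:ward}), we have $\kappa_p>0$ on a non-empty open set of densities.

\section{Strategy of proof}\label{sec:strategy}

\subsection{Outline}
On tagged fields, let $\bar A$ be the multiplication by $\as$ when the active point is $x_0$, and by $\ab$ otherwise. Put $\bar H:=\nabla^*\bar A\nabla$ and $\bar P_t:=e^{-t\bar H}$. This semigroup preserves the levels and is a Fourier multiplier on each of them. On level $1$ of $\HH_0$ it is the convolution with the heat kernel $\Phi_t$ of $\nabla\cdot\DD\nabla$. We regard $\Phi_t$ as an element of $\HH_0$ supported on level $1$.

The first estimate controls the diameter and the number of points.

\begin{proposition}[Localization]\label{prop:loc}
There is $\theta_0(d,\Lambda)\in(0,1]$ such that the following holds in $\Hb$ and in $\HH_k$, uniformly in $k$.
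\begin{enumerate}
\item For $0\le\theta\le\theta_0$ and $t\geq0$,
\[
\|e^{\theta r}P_tu\|^2+\int_0^t\|e^{\theta r}\nabla P_su\|^2\,\d s\le e^{C\theta^2t}\|e^{\theta r}u\|^2 .
\]
\item If $\lambda\in(0,1]$, $0\le\theta\le\theta_0\sqrt\lambda$ and $(\lambda+H)w=\nabla^*G$, then
\[
\sqrt\lambda\,\|e^{\theta r}w\|+\|e^{\theta r}\nabla w\|\le C\|e^{\theta r}G\| .
\]
\item For every integer $m\ge0$, we have $\|\NN^mP_tu\|\le C_m\|\NN^mu\|$ for all $t\ge0$, and $\|\NN^m(1+H)^{-1}\nabla^*\a p\|\le C_m|p|$.
\end{enumerate}
The constants in \textup{(1)} and \textup{(2)} do not depend on $\rho$, and these two bounds also hold with $\a$ replaced by $\bar A$ or by the identity.
\end{proposition}

The second compares the two semigroups.

\begin{proposition}[Homogenization]\label{prop:hom}
For all $k\in\R^d$, $f\in\HH_k$ and $t\ge1$,
\[
\|P_tf-\bar P_tf\|\le Ct^{-\beta}\|\NN^2f\| .
\]
\end{proposition}

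For $u\in\HH_0$ we define the \emph{dipole moment} and an exponent by
\[
\mm(u):=\int_{\R^d}y\,u(\{0,y\})\,\d y,\qquad \nu:=\frac d4+\frac12 .
\]
The two estimates together give the following statement, proved in Section~\ref{sec:iter}.

\begin{proposition}[Dipole asymptotics]\label{prop:dipole}
Let $v\in\HH_0$ have zero integral on every level, and suppose that $\|e^{\theta_0r}v\|$ and all the $\|\NN^mv\|$ are finite. There is $\mm_\infty\in\R^d$ such that, for $t\ge1$,
\[
|\mm(P_tv)-\mm_\infty|\le Ct^{-\beta},\qquad \|P_tv+\mm_\infty\cdot\nabla\Phi_t\|\le Ct^{-\nu-\beta}.
\]
The constant depends on $v$ only through upper bounds on these norms.
\end{proposition}

We apply it to $v:=(1+H)^{-1}b$, with $|p|=1$. The field $\a p$ is supported in $\{r\le2\}$, so Proposition~\ref{prop:loc} bounds the required norms. Moreover $v=\nabla^*\a(p-\nabla v)$ is the divergence of an exponentially decaying field, so its integral vanishes on every level. The third estimate identifies the limit.

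\begin{proposition}[Amplitude]\label{prop:ward}
The map $\rho\mapsto\ab$ is continuous and $\rho\mapsto\as$ is $C^1$. For $v=(1+H)^{-1}b$, we have $\rho\,\mm_\infty=\cc p$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
By the spectral theorem and Proposition~\ref{prop:dipole},
\[
\|HP_tv\|\le Ct^{-1}\|P_{t/2}v\|\le Ct^{-\nu-1}.
\]
Hence $P_tb=(1+H)P_tv$ equals $-\mm_\infty\cdot\nabla\Phi_t+O(t^{-\nu-\beta})$ in norm. Lemma~\ref{lem:msd} gives $Z_p(t)=-\|P_{t/2}b\|^2$. Finally,
\[
\|\mm_\infty\cdot\nabla\Phi_{t/2}\|^2=\rho\int|\mm_\infty\cdot\xi|^2e^{-t\xi\cdot\DD\xi}\frac{\d\xi}{(2\pi)^d}
=\frac{\rho\,\mm_\infty\cdot\DD^{-1}\mm_\infty}{2t\,(4\pi t)^{d/2}\sqrt{\det\DD}},
\]
and this is $\kappa_pt^{-1-d/2}$ by Proposition~\ref{prop:ward}.
\end{proof}

\subsection{Iteration over time scales}\label{sec:iter}

\begin{proof}[Proof of Proposition~\ref{prop:dipole}]
Write $v_t:=P_tv$ and $\|u\|_\ell:=\|e^{r/\ell}u\|$. Let $\beta\le\frac14$ be an exponent for which Proposition~\ref{prop:hom} holds.

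\emph{Step 1: A priori bounds.} Test the equation for $v_t$ against $\chi(r/n)$ restricted to one level, and let $n\to\infty$. By Proposition~\ref{prop:loc}(1), the integral of $v_t$ on that level is conserved, so it is zero.

For $s\ge1$, Proposition~\ref{prop:loc} gives $\|v_s\|_{\sqrt s/\theta_0}\le C$ and $\|\NN^mv_s\|\le C_m$. By H\"older's inequality, for every $\eps\in(0,1)$,
\begin{equation}\label{eq:interp}
\|v_s\|_{\sqrt s/(\eps\theta_0)}+\|\NN^2v_s\|\le C_\eps\|v_s\|^{1-\eps}.
\end{equation}

\emph{Step 2: The homogenized evolution.} By the Cauchy--Schwarz inequality, every $u\in\HH_0$ satisfies
\begin{equation}\label{eq:mbound}
|\mm(u)|\le C\ell^{2\nu}\|u\|_\ell .
\end{equation}
Suppose that $u$ has zero integral on every level. In particular it vanishes on level $0$. On level $m$ the symbol of $\bar H$ is at least $|\xi|^2$, where $\xi=(\xi_1,\dots,\xi_m)$ is dual to $(y_1,\dots,y_m)$. We bound $\bar P_tu$ level by level.
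\begin{itemize}
\item On level $1$, we have $|\hat u(\xi)+i\xi\cdot\mm(u)|\le C|\xi|^2\ell^{2+d/2}\|u\|_\ell$. So $\bar P_tu+\mm(u)\cdot\nabla\Phi_t$ has norm at most $C(\ell^2/t)^{\nu+1/2}\|u\|_\ell$ there.
\item On level $m\in\{2,3\}$, we have $|\hat u(\xi)|\le C|\xi|\ell^{1+md/2}\|u\|_\ell$. The norm is at most $C(\ell^2/t)^{1/2+md/4}\|u\|_\ell$.
\item On the levels $m\ge4$, use the $L^1\to L^2$ bound of the heat semigroup in $y_1,\dots,y_4$ only. Its constant does not depend on $m$, and the total norm is at most $C(\ell^2/t)^{d}\|u\|_\ell$.
\end{itemize}
All three exponents are at least $\nu+\frac14$. Now write $v_t=P_{t-s}v_s$ and apply Proposition~\ref{prop:hom} and \eqref{eq:interp}. For $1\le s\le t/2$, we obtain
\begin{equation}\label{eq:step}
\begin{split}
\|v_t+\mm(v_s)\cdot\nabla\Phi_{t-s}\|&\le C_\eps\big((s/t)^{\nu+\frac14}+t^{-\beta}\big)\|v_s\|^{1-\eps},\\
|\mm(v_s)|&\le C_\eps s^\nu\|v_s\|^{1-\eps}.
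\end{split}
\end{equation}

\emph{Step 3: Almost sharp decay.} Let $\gamma:=\beta/(\nu+\frac14)$ and $s:=t^{1-\gamma}$, with $t$ large. Since $\|\nabla\Phi_t\|\le Ct^{-\nu}$, \eqref{eq:step} yields
\[
\|v_t\|\le C_\eps t^{-\gamma\nu}\|v_s\|^{1-\eps}.
\]
Thus a bound $\|v_t\|\le Ct^{-a}$ implies the same bound with $a$ replaced by $\gamma\nu+(1-\gamma)(1-\eps)a$. We start from $a=0$ and iterate finitely many times, with $\eps$ small. For every $\eta>0$, this gives
\begin{equation}\label{eq:almost}
\|v_t\|\le C_\eta t^{-\nu+\eta},\qquad t\ge1 .
\end{equation}

\emph{Step 4: Convergence of the dipole.} Let $s\ge1$, $t\in[2s,4s]$ and $w:=v_t-\bar P_{t-s}v_s$. The semigroup $\bar P$ conserves $\mm$, so $\mm(w)=\mm(v_t)-\mm(v_s)$. By Proposition~\ref{prop:hom}, \eqref{eq:interp} and \eqref{eq:almost}, we have $\|w\|\le C_\eta s^{-\nu-\beta+\eta}$ for every $\eta>0$. By Proposition~\ref{prop:loc}(1), we have $\|w\|_{\sqrt s/\theta_0}\le C$. H\"older's inequality and \eqref{eq:mbound} give
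\[
|\mm(w)|\le C_\eps s^\nu\|w\|^{1-\eps}\le Cs^{-\beta/2}
\]
for $\eps$ and $\eta$ small. Summing over dyadic scales, $\mm(v_t)=\mm_\infty+O(t^{-\beta/2})$.

\emph{Step 5: Conclusion.} Take $s=t^{1-\gamma}$ again. By \eqref{eq:almost}, the first right-hand side in \eqref{eq:step} is $O(t^{-\nu-\gamma/8})$ for $\eps$ and $\eta$ small. Replacing $\mm(v_s)$ by $\mm_\infty$ costs $Cs^{-\beta/2}t^{-\nu}$. Replacing $\Phi_{t-s}$ by $\Phi_t$ costs $Cs\,t^{-\nu-1}$. The proposition follows with a smaller $\beta$.
\end{proof}

\subsection{Heat kernel}

\begin{proof}[Proof of Theorem~\ref{thm:hk}]
\emph{Step 1: A Nash argument.} For $u\in\HH_k$ we have $\sum_{z\in S}\nabla_zu=iku$. Therefore $\|\nabla u\|\ge|k|\,\|\NN^{-1/2}u\|$. Let $u_t:=P_t\1_k$. By H\"older's inequality and Proposition~\ref{prop:loc}(3),
\[
\|u_t\|^{2+2/m}\le\|\NN^{-1/2}u_t\|^2\,\|\NN^{m/2}u_t\|^{2/m}\le C_m\|\NN^{-1/2}u_t\|^2 .
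\]
So $\frac{\d}{\d t}\|u_t\|^2\le-c_m|k|^2\|u_t\|^{2+2/m}$. For every $m$, it follows that
\begin{equation}\label{eq:nash}
\|u_t\|\le C_m(1+t|k|^2)^{-m}.
\end{equation}
By \eqref{eq:char}, $|u_t(\mu)|\le1$. Hence \eqref{eq:nash} also holds in $L^q(\Pro)$, with a constant depending on $m$ and $q$. Fourier inversion shows that $\Psi_t^\mu$ exists and is smooth. It also shows that $\mathcal X:=t^{(d+1)/2}\sup_x|\nabla\Psi^\mu_t(x)|$ has moments of every order, uniformly in $t$.

\emph{Step 2: Gaussian bound.} Let $a:=t^{d/2}\Psi_t^\mu(x)$, and let $M\le1$ be the mass of $\Psi_t^\mu$ in $B_{\sqrt t}(x)$. We have $\Psi_t^\mu\ge\frac12\Psi_t^\mu(x)$ on the ball of radius $\sqrt t\min(1,a/2\mathcal X)$ around $x$. Hence $M\ge ca\min(1,a/\mathcal X)^d$, and so $a\le C(1+\mathcal X)M^{1/(d+1)}$. Lemma~\ref{lem:msd} gives $\Er[M]\le Ce^{-c|x|^2/t}$. H\"older's inequality now yields \eqref{eq:gauss}.

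\emph{Step 3: Local limit theorem.} Let $w_t:=P_t\1_k-\bar P_t\1_k$, and note that $\bar P_t\1_k=e^{-tk\cdot\as k}\1_k$. Proposition~\ref{prop:hom} gives $\|w_t\|\le Ct^{-\beta}$. By \eqref{eq:nash} and the spectral theorem, $\|w_t\|+t\|\partial_tw_t\|\le C_m(1+t|k|^2)^{-m}$. Hence
\[
\Er\Big[\sup_{t_0\le t\le2t_0}|w_t|^2\Big]\le\|w_{t_0}\|^2+2\int_{t_0}^{2t_0}\|w_t\|\,\|\partial_tw_t\|\,\d t\le C_mt_0^{-\beta}(1+t_0|k|^2)^{-m}.
\]
Fourier inversion and Minkowski's inequality give \eqref{eq:llt} for $t\in[t_0,2t_0]$. We conclude by summing over dyadic intervals.
\end{proof}

\section{Localization estimate}\label{sec:loc}

We prove Proposition~\ref{prop:loc}. It rests on two commutation properties of $\a$.

\subsection{The diameter}
Let $r'(S,z)$ be the diameter of $S$ after the spectators in $B_1(z)$ have been deleted. By (A), $r'$ commutes with $\a$. Since $z$ is not deleted, $0\le r-r'\le2$. In particular, $\a$ changes the diameter by at most $2$.

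Let $\omega$ be a bounded $\theta$-Lipschitz function, with $\theta\le1$. We have
\[
e^{\omega(r)}\a e^{-\omega(r)}=e^{\omega(r)-\omega(r')}\a e^{\omega(r')-\omega(r)},
\]
and this operator is within $C\theta$ of $\a$ in norm. Also $|\nabla[\omega(r)]|\le\sqrt2\,\theta$. For $\theta$ small enough, Young's inequality therefore gives
\begin{equation}\label{eq:davies}
\Re\la\nabla(e^{2\omega(r)}u),\a\nabla u\ra\ge\tfrac12\|e^{\omega(r)}\nabla u\|^2-C\theta^2\|e^{\omega(r)}u\|^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:loc}\,(1) and (2)]
Take $\omega(r)=\theta\min(r,n)$, and test the equation against $e^{2\omega(r)}$ times the solution. For (1), apply \eqref{eq:davies} and Gronwall's lemma. For (2), absorb the last term of \eqref{eq:davies} by choosing $\theta_0$ so small that $C\theta^2\le\lambda/2$. Then let $n\to\infty$. Only property (A) has been used.
\end{proof}

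\subsection{The number of points}
Let $n$ be the number of spectators, and $(n)_j:=n(n-1)\cdots(n-j+1)$. By (K1) and (K3), for fields $G$ and $G'$,
\[
\la(n)_jG,G'\ra=\rho^j\int_{(\R^d)^j}\la D_YG,D_YG'\ra\,\d Y,
\]
where $D_Y$ acts on the random vectors $G_z(\mu)$. The discrete Leibniz rule reads
\begin{equation}\label{eq:leibniz}
D_Y(\a G_z)=\a(\mu+Y)\,D_YG_z+\sum_{Y'\subsetneq Y}(D_{Y\setminus Y'}\a)(\mu+Y')\,D_{Y'}G_z ,
\end{equation}
where $\mu+Y$ is $\mu$ with the points of $Y$ added. The matrix $D_{Y\setminus Y'}\a$ is bounded by $2^j\Lambda$, and it vanishes unless $Y\setminus Y'\subset B_1(z)$. With $Q_j:=\la(n)_jG,G\ra$, we obtain
\[
\Re\la(n)_jG,\a G\ra\ge Q_j-C_jQ_j^{1/2}\sum_{i<j}Q_i^{1/2},\qquad
\la(n)_j\a G,\a G\ra\le C_j\sum_{i\le j}Q_i .
\]
The second bound shows that $\|\NN^m\a p\|\le C_m|p|$.

The difference $\NN-n\in\{1,2\}$ is determined by the type of the active point, and so commutes with $\a$. We expand $\NN^j$ in the polynomials $(n)_i$, $i\le j$. For a field supported on finitely many levels and $j\geq1$, this gives
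\[
\Re\la\NN^jG,\a G\ra\ge\tfrac12\la\NN^jG,G\ra-C_j\la\NN^{j-1}G,G\ra .
\]
Set $\mathcal W:=\sum_{j=0}^{2m}A_j\NN^j$, with $A_{2m}=1$ and $A_{j-1}=4C_jA_j$. Then $\mathcal W$ is comparable to $\NN^{2m}$, and
\begin{equation}\label{eq:number}
\Re\la\mathcal WG,\a G\ra\ge\tfrac14\la\mathcal WG,G\ra .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:loc}\,(3)]
Restrict the form to kernels supported in $\{\NN\le M\}$. On this space $\mathcal W$ is bounded and commutes with $\nabla$. Test the restricted equations against $\mathcal W$ times the solution. By \eqref{eq:number}, $\la\mathcal Wu_t,u_t\ra$ is non-increasing along the restricted semigroup. Likewise, the restricted solution of $(1+H)w=\nabla^*\a p$ satisfies $\|\mathcal W^{1/2}w\|\le C\|\mathcal W^{1/2}\a p\|$.

These subspaces increase with $M$, and their union is dense in the form domain. The restricted solutions therefore converge as $M\to\infty$, and Fatou's lemma concludes.
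\end{proof}

\section{Correctors, two-scale expansion and amplitude}\label{sec:tools}

\subsection{Correctors}
In this subsection we work in $\HH_0$ or in $\Hb$. We write $\bar A$ for the corresponding matrix, $\as$ or $\ab$, and take $|p|\le1$.

\begin{lemma}[Local correctors]\label{lem:cell}
There is $\alpha(d,\Lambda)\in(0,1]$ with the following property. For every $\ell\ge2$ there exist a kernel $\phi_p$ and a field $\sigma_p$, linear in $p$, supported in $\{r\le\ell\}$ and vanishing on level $0$, such that
\begin{gather*}
\|\phi_p\|\le C\ell,\qquad \|\nabla\phi_p\|+\|\sigma_p\|\le C,\\
\|\a(p+\nabla\phi_p)-\bar Ap-\sigma_p\|\le C\ell^{-\alpha},\qquad \|\nabla^*\sigma_p\|\le C\ell^{-1-\alpha}.
\end{gather*}
Moreover, $|\as^\lambda-\as|+|\ab^\lambda-\ab|\le C\lambda^{\beta}$ for $\lambda\in(0,1]$.
\end{lemma}

\begin{proof}
\emph{Step 1: The Helmholtz projection.} Let $K$ be the orthogonal projection onto the closure of the gradients, and $K_\lambda:=\nabla(\lambda+\nabla^*\nabla)^{-1}\nabla^*$. Both vanish on level $0$. On level $m\ge1$ they are the Fourier multipliers $\zeta\otimes\zeta/|\zeta|^2$ and $\zeta\otimes\zeta/(\lambda+|\zeta|^2)$, where $\zeta=(-\sum_j\xi_j,\xi_1,\dots,\xi_m)$. Their difference is bounded by $\lambda/(\lambda+\tau^2)$, where $\tau$ is the first coordinate of $\xi_1$. If $G$ is supported in $\{r\le\ell\}$, the Cauchy--Schwarz inequality in the first coordinate of $y_1$ gives
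\begin{equation}\label{eq:low}
\|(K-K_\lambda)G\|^2\le C\ell\sqrt\lambda\,\|G\|^2 ,
\end{equation}
uniformly in the level.

Let $\Pi_j$ be the indicator of $\{2^j\le r+1<2^{j+1}\}$, for $j\ge0$. For $i\ge j+3$, take $\lambda=2^{-i-j}$. Proposition~\ref{prop:loc}(2), for the identity coefficient, gives $\|\Pi_iK_\lambda\Pi_j\|\le C\exp(-c2^{(i-j)/2})$. With \eqref{eq:low} and the symmetry of $K$, we obtain
\begin{equation}\label{eq:offdiag}
\|\Pi_iK\Pi_j\|\le C2^{-|i-j|/4}\qquad\text{for all }i,j\ge0 .
\end{equation}
The operator $1-\a/\Lambda$ satisfies the same bound, since it changes $r$ by at most $2$.

\emph{Step 2: Decay of the exact corrector.} Let $g$ be the unique field in the range of $K$ such that $K\a(p+g)=0$. It realizes the infimum in \eqref{eq:ab}. The field $\sigma:=\a(p+g)-\bar Ap$ vanishes on level $0$ and satisfies $\nabla^*\sigma=0$. We have
\[
g=K(1-\a/\Lambda)g-\Lambda^{-1}K\a p,\qquad \|K(1-\a/\Lambda)\|\le1-\Lambda^{-1}.
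\]
Let $\omega:=\sum_j2^{\alpha_0\min(j,n)}\Pi_j$, with $0<\alpha_0\le\frac18$. Summing \eqref{eq:offdiag} diagonal by diagonal,
\[
\|\omega K\omega^{-1}-K\|\le C\sum_{h\in\mathbb Z}(2^{\alpha_0|h|}-1)2^{-|h|/4}\le C\alpha_0 .
\]
The same holds for $1-\a/\Lambda$. For $\alpha_0(d,\Lambda)$ small enough, the operator $\omega K(1-\a/\Lambda)\omega^{-1}$ thus has norm at most $1-(2\Lambda)^{-1}$. Since $\a p$ is supported in $\{r\le2\}$, we get $\|\omega g\|\le C$, uniformly in $n$. Hence
\begin{equation}\label{eq:decay}
\|\1_{\{r\ge\ell\}}g\|+\|\1_{\{r\ge\ell\}}\sigma\|\le C\ell^{-\alpha_0}.
\end{equation}

\emph{Step 3: Truncation.} Let $\lambda:=\ell^{-1}$ and $\psi:=(\lambda+\nabla^*\nabla)^{-1}\nabla^*g$. Then $\|\psi\|\le C\ell^{1/2}$ and $g-\nabla\psi=(K-K_\lambda)g$. Split $g$ at $r=\ell^{1/4}$ and use \eqref{eq:low} and \eqref{eq:decay}. This gives $\|g-\nabla\psi\|\le C\ell^{-\alpha}$ with $\alpha:=\alpha_0/4$.

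Set $\phi_p:=\chi(r/\ell)\psi$ and $\sigma_p:=\chi(r/\ell)\sigma$. Then
\[
\|\nabla\phi_p-g\|+\|\sigma_p-\sigma\|\le C\ell^{-\alpha},\qquad \nabla^*\sigma_p=-\nabla[\chi(r/\ell)]\cdot\sigma ,
\]
and the stated bounds follow from \eqref{eq:decay}. Finally, use $\phi_p$ as a test function in the variational formula for $\as^\lambda$ or $\ab^\lambda$, for an arbitrary $\lambda\in(0,1]$. The excess over $p\cdot\bar Ap$ is at most $C(\lambda\ell^2+\ell^{-\alpha})$, and we take $\ell=2\lambda^{-1/3}$.
\end{proof}

\subsection{Two-scale expansion}
We first observe that slowly varying kernels give little weight to close pairs. For a kernel or a field $u$ in $\HH_k$,
\begin{equation}\label{eq:pairs}
\|\1_{\{\delta\le\ell\}}u\|^2\le C\ell\,\|\NN^{3/2}u\|\,\|\nabla u\| .
\end{equation}
Indeed, every pair contains an untagged point. In one coordinate of that point we apply $\int_I|u|^2\le2|I|\int_\R|u||u'|$, where $I$ is an interval of length $2\ell$. We then sum over the pairs.

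Next we describe how a point is replaced by a cluster. Let $\ell\ge2$ and $\ell'\ge10\ell$. Let $W$ be a field in $\HH_k$ that vanishes on $\{\delta<\ell'\}$, with $\|\nabla W\|<\infty$.

A \emph{profile} $\psi$ is a family of kernels, or of fields, $\psi_p$ on both tagged and untagged shapes, supported in $\{r\le2\ell\}$ and linear in $p\in\mathbb C^d$. We write $\|\psi\|^2$ for the sum of the squared norms over the two types and over $p$ in the canonical basis. For $T\subset S$ and $x\in\R^d$, let
\[
W[T,x]:=W\big((S\setminus T)\cup\{x\},x\big),
\]
where $x$ is tagged if $T$ contains the tagged point. Let $c(T)$ be the barycentre of $T$. We define
\[
(\psi*W)(S):=\sum_{T\subset S}\psi_{W[T,c(T)]}(T),\qquad
(\psi\star W)(S,z):=\sum_{T\subset S,\ T\ni z}\psi_{W[T,z]}(T,z).
\]
The product $*$ is used only for profiles that vanish on level $0$. If $\psi$ is a field, $\psi*W$ is the field given by the same formula at the active point $z$, with the sum restricted to $T\ni z$. The product $\star$ is used only for fields. Note that the profiles $p$ and $\bar Ap$ give $p\star W=W$ and $(\bar Ap)\star W=\bar AW$.

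\begin{lemma}\label{lem:dress}
Whenever the terms are defined, the following hold.
\begin{enumerate}
\item $\|\psi*W\|\le\|\psi\|\|W\|$ and $\|\psi\star W\|\le\|\psi\|\|W\|$.
\item $\|\psi*W-\psi\star W\|\le C\ell\,\|\psi\|\|\nabla W\|$.
\item $\nabla(\psi*W)-(\nabla\psi)*W$ and $\nabla^*(\psi*W)-(\nabla^*\psi)*W$ are supported in $\{\delta\le2\ell\}$, and have norm at most $C\|\psi\|\|\nabla W\|$.
\item If $\psi$ is supported in $\{r\le\ell\}$, then $\a(\psi\star W)=(\a\psi)\star W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Because $W$ is supported on $\ell'$-separated sets, each sum has at most one non-zero term. For $*$, the set $T$ must consist of the points of $S$ that have another point within distance $2\ell$. For fields, with either product, we must have $T=S\cap B_{3\ell}(z)$. So the square of each sum is the sum of the squares.

Use (K3) to integrate over $T$ and $S\setminus T$ separately, and split the measure on $T$ into shape and barycentre. Integrating over $S\setminus T$ and the barycentre reproduces the integral that defines $\|W\|^2$, the barycentre being the active point. This proves (1) for $*$. For a fixed shape and a fixed choice of active point, $z-c(T)$ is a constant vector of length at most $2\ell$. Translating by this vector proves (1) for $\star$. The bound $\|f(\cdot+h)-f\|_{L^2}\le|h|\|\nabla f\|_{L^2}$ proves (2).

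Statement (3) is the product rule, with the same change of variables. The map $S\mapsto(S\setminus T)\cup\{c(T)\}$ is $1$-Lipschitz, so the constant does not depend on the level.

For (4), fix $z$ and $x_0$. The field $\psi\star W$ is a sum over the basis of products of two factors. The factor from $\psi$ depends on the spectators in $B_{3\ell}(z)$, and the factor from $W$ on those outside. By (K2) and (A), $\a$ acts on the first factor only. If the cluster is untagged, then $|x_0-z|\ge\ell'$ on the support, so the tagged particle does not affect $\a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hom}]
Normalize $\|\NN^2f\|=1$. For $\lambda=R^{-2}\le1$, set $\mathcal R:=\lambda(\lambda+H)^{-1}$ and $\bar{\mathcal R}:=\lambda(\lambda+\bar H)^{-1}$. We first show that
\begin{equation}\label{eq:resolvent}
\|\mathcal Rf-\bar{\mathcal R}f\|\le C\lambda^\beta .
\end{equation}
We may assume that $R$ is large. Fix the scales
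\[
\ell:=R^{1-\alpha/4},\qquad \ell':=R^{1-\alpha/16}.
\]

\emph{Step 1: Setting up.} Let $u:=\mathcal Rf$ and $U:=\bar{\mathcal R}f$. The Fourier transform on each level gives
\[
\|\NN^2U\|+R\|\NN^2\nabla U\|+R^2\|\nabla^2U\|\le C .
\]
Define $W:=(1-\chi(\delta/2\ell'))\nabla U$, which vanishes on $\{\delta<\ell'\}$. By \eqref{eq:pairs},
\begin{equation}\label{eq:W}
\|W\|\le\frac CR,\qquad \|\nabla W\|\le\frac C{R\ell'},\qquad \|W-\nabla U\|\le\frac CR\Big(\frac{\ell'}R\Big)^{1/2}.
\end{equation}

\emph{Step 2: The flux.} Let $\phi$ and $\sigma$ be the profiles given by Lemma~\ref{lem:cell} at scale $\ell$, and let $\tilde U:=U+\phi*W$. Put
\[
\eps:=(\ell'/R)^{1/2}+\ell/\ell'+\ell^{-\alpha}.
\]
Below, $O(\cdot)$ refers to the norm of fields. By \eqref{eq:W} and Lemma~\ref{lem:dress}(2)--(3),
\[
\nabla\tilde U=(p+\nabla\phi)\star W+O(\eps/R).
\]
Apply $\a$, then use Lemma~\ref{lem:dress}(4), Lemma~\ref{lem:cell} and Lemma~\ref{lem:dress}(1)--(2). We find
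\[
\a\nabla\tilde U=\bar AW+\sigma\star W+O(\eps/R)=\bar A\nabla U+\sigma*W+E,\qquad \|E\|\le C\eps/R .
\]
Consequently
\begin{equation}\label{eq:twoscale}
(\lambda+H)\tilde U=\lambda f+\lambda\,\phi*W+\nabla^*(\sigma*W)+\nabla^*E .
\end{equation}

\emph{Step 3: Duality.} Let $f':=U-u$ and $w:=\mathcal Rf'$. Since $\mathcal R=\lambda\int_0^\infty e^{-\lambda t}P_t\,\d t$, Proposition~\ref{prop:loc}(3) gives $\|\NN^2f'\|+\|\NN^2w\|\le C$. The energy estimate gives $\|\nabla w\|\le C/R$. By \eqref{eq:pairs}, it follows that $\|\1_{\{\delta\le2\ell\}}w\|\le C(\ell/R)^{1/2}$.

Pair \eqref{eq:twoscale} with $R^2w$, and use $\la f,w\ra=\la u,f'\ra$. This yields
\[
\|f'\|^2=\la\phi*W,w-f'\ra+R^2\la\nabla^*(\sigma*W),w\ra+R^2\la E,\nabla w\ra .
\]
We bound the middle term by Lemma~\ref{lem:dress}(3) and the estimate on $\nabla^*\sigma$. Altogether,
\[
\|f'\|^2\le C\Big(\frac\ell R+R\,\ell^{-1-\alpha}+\frac R{\ell'}\Big(\frac\ell R\Big)^{1/2}+\eps\Big)\le CR^{-\alpha/32}.
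\]
This proves \eqref{eq:resolvent}.

\emph{Step 4: From resolvents to semigroups.} Differentiating $P_{t-s}\mathcal R\bar{\mathcal R}\bar P_s$ in $s$ gives
\[
\mathcal R\bar{\mathcal R}\bar P_t-P_t\mathcal R\bar{\mathcal R}=\lambda\int_0^tP_{t-s}(\bar{\mathcal R}-\mathcal R)\bar P_s\,\d s .
\]
We also have
\begin{align*}
\bar P_t-\mathcal R\bar{\mathcal R}\bar P_t&=(1-\bar{\mathcal R}^2)\bar P_t+(\bar{\mathcal R}-\mathcal R)\bar{\mathcal R}\bar P_t,\\
P_t-P_t\mathcal R\bar{\mathcal R}&=P_t(1-\mathcal R^2)+P_t\mathcal R(\mathcal R-\bar{\mathcal R}).
\end{align*}
The operators $\bar P_s$ and $\bar{\mathcal R}$ are contractions that commute with $\NN$. By \eqref{eq:resolvent} and the spectral theorem,
\[
\|P_tf-\bar P_tf\|\le C\big(t\lambda^{1+\beta}+\lambda^\beta+(\lambda t)^{-1}\big).
\]
The choice $\lambda=t^{-1/(1+\beta/2)}$ completes the proof.
\end{proof}

\subsection{Amplitude}

\begin{proof}[Proof of Proposition~\ref{prop:ward}]
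Fix $\lambda\in(0,1]$, and let $G^\lambda$ be the field \eqref{eq:massive} in $\HH_0$. It decays exponentially, by Proposition~\ref{prop:loc}(2), and $\nabla^*G^\lambda=\lambda(\lambda+H)^{-1}b$. Integrate by parts on level $1$ against $y=x_1-x_0$. This gives
\begin{equation}\label{eq:IJ}
\begin{gathered}
\mm\big(\lambda(\lambda+H)^{-1}b\big)=I-J,\\
I:=\int G^\lambda(\{0,y\},y)\,\d y,\qquad J:=\int G^\lambda(\{0,y\},0)\,\d y .
\end{gathered}
\end{equation}
We claim that $\ab^\lambda$ is continuous in $\rho$, that $\as^\lambda$ is $C^1$ in $\rho$, and that
\begin{equation}\label{eq:claim}
\rho I=(\ab^\lambda-\as^\lambda)p,\qquad J=\partial_\rho\as^\lambda\,p .
\end{equation}

\emph{Step 1: The identity on a torus.} All the definitions of Section~\ref{sec:pre} make sense on the torus $\mathbb T_L$ of large side $L$. There the equations decouple according to the number of particles.

Consider $n+1$ labelled particles $x_0,\dots,x_n$. Let $p^i$ be the vector $p$ attached to particle $i$, and let $\phi^i\in H^1(\mathbb T_L^{n+1})$ solve
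\[
\lambda\phi^i+\nabla^*\a(p^i+\nabla\phi^i)=0 .
\]
Let $\gamma_n^{ij}\in\R^d$ be the average over $\mathbb T_L^{n+1}$ of the component of $\a(p^i+\nabla\phi^i)$ at particle $j$. These vectors are bounded and do not depend on $\rho$. By relabelling, $\gamma_n^{ij}=\gamma_n^{ji}$.

The tagged problem \eqref{eq:massive} is solved by $\phi^0$. By linearity, the untagged one is solved by $\sum_i\phi^i$. Let $n$ be Poisson with mean $\rho L^d$, and mark the torus quantities by the index $L$. The Mecke formula and the definition of kernels give
\begin{gather*}
\ab_{\mathrm s,L}^{\lambda}p=\mathbb E[\gamma_n^{00}],\qquad
\ab_L^{\lambda}p=\mathbb E\Big[\sum_{i=0}^n\gamma_n^{i0}\Big],\\
\rho I_L=\mathbb E\Big[\sum_{j=1}^n\gamma_n^{0j}\Big],\qquad
J_L=L^d\,\mathbb E[\gamma_{n+1}^{00}-\gamma_n^{00}] .
\end{gather*}
These four quantities are smooth in $\rho$. The first identity in \eqref{eq:claim} follows on the torus from $\gamma^{ij}_n=\gamma^{ji}_n$, and the second by differentiating the Poisson weights.

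\emph{Step 2: Infinite volume.} In this step the constants may depend on $\lambda$. Let $\phi^\lambda$ solve \eqref{eq:massive} on $\R^d$, for either type, and let $\tilde\phi:=\chi(20r/L)\phi^\lambda$. By Proposition~\ref{prop:loc}(2), $\tilde\phi-\phi^\lambda$ and its gradient have norm $O(e^{-cL})$.

The residual $\lambda\tilde\phi+\nabla^*\a(p+\nabla\tilde\phi)$ is supported in $\{r\le L/10\}$, so multiplying it by $\chi(5r/L)$ does not change it. It can therefore be written as $f+\nabla^*F$, where $f$ and $F$ are supported in $\{r\le L/5\}$ and have norm $O(e^{-cL})$.

Shapes of such small diameter are the same on the torus and on $\R^d$, and so is the action of $\nabla$ and $\a$ on them. The energy estimate on the torus then shows that the torus flux differs from $\a(p+\nabla\tilde\phi)$ by $O(e^{-cL})$ in norm. Integrating over level $1$ costs a factor $L^{d/2}$. Hence the four quantities of Step~1 converge to their counterparts on $\R^d$, locally uniformly in $\rho$. This proves the claim.

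\emph{Step 3: The limit $\lambda\to0$.} By \eqref{eq:IJ} and \eqref{eq:claim},
\begin{equation}\label{eq:ward}
\rho\,\mm\big(\lambda(\lambda+H)^{-1}b\big)=\big(\ab^\lambda-\partial_\rho(\rho\,\as^\lambda)\big)p .
\end{equation}
With $v=(1+H)^{-1}b$, the resolvent identity reads
\[
\lambda(\lambda+H)^{-1}b=\lambda v+(1-\lambda)\,\lambda\int_0^\infty e^{-\lambda t}P_tv\,\d t .
\]
By Proposition~\ref{prop:loc}(1), the integral converges in the norm $\|e^{\theta r}\cdot\|$ for small $\theta>0$. We may thus apply $\mm$ under the integral sign. By Proposition~\ref{prop:dipole}, the left side of \eqref{eq:ward} tends to $\rho\,\mm_\infty$, locally uniformly in $\rho$.

By Lemma~\ref{lem:cell}, $\ab^\lambda\to\ab$ and $\as^\lambda\to\as$ locally uniformly. So $\ab$ is continuous, and the continuous functions $\partial_\rho(\rho\,\as^\lambda)$ converge locally uniformly. Hence $\as$ is $C^1$, and the limit of \eqref{eq:ward} is $\rho\,\mm_\infty=\cc p$.
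\end{proof}

\begin{remark}\label{rem:small}
The amplitude is non-zero at any prescribed density for suitable weak interactions. Let $\a_\circ=(1+\eps V)\mathrm{Id}$, where $V$ depends only on the particles in $B_1$ and $0\le V\le1$. Then $b=\eps\nabla^*(Vp)$. Proposition~\ref{prop:dipole} applies to $v/\eps$ with constants that are uniform in $\eps\in(0,1]$.

For fixed $t$, $\mm(P_tv/\eps)$ converges as $\eps\to0$ to its value for the identity coefficient, by norm convergence and the uniform exponential bounds. For that coefficient the resolvent $(1+H)^{-1}$ and the semigroup conserve $\mm$. The limit is therefore $\mm(\nabla^*(Vp))=-\partial_\rho\Er[V(\mu+\delta_0)]\,p$. Letting $t\to\infty$, we get
\[
\lim_{\eps\to0}\eps^{-1}\cc=-\rho\,\partial_\rho\Er[V(\mu+\delta_0)]\,\mathrm{Id}.
\]
For $V=\1_{\{\mu(B_1)=1\}}$ the limit is $\rho|B_1|e^{-\rho|B_1|}\mathrm{Id}\neq0$.
\end{remark}

\end{document}
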